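\documentclass{amsart}
\usepackage{amssymb,amsmath}
\newcommand\C{\mathbb C}
\newcommand\Z{\mathbb Z}
\newcommand\Ga{\Gamma}
\newcommand\eps{\varepsilon}
\newcommand\ph{\varphi}
\newcommand\rr{\mathfrak r}
\newcommand\FF{\mathfrak F}
\newcommand\cA{\mathcal A}
\newcommand\cB{\mathcal B}
\newcommand\cD{\mathcal D}
\newcommand\cI{\mathcal I}
\newcommand\cJ{\mathcal J}
\newcommand\cP{\mathcal P}
\newcommand\cR{\mathcal R}
\newcommand\cT{\mathcal T}
\newcommand\cU{\mathcal U}
\newcommand\cV{\mathcal V}
\newcommand\cW{\mathcal W}
\newcommand\rtr{\rtimes_{red}}
\newcommand\tm{\otimes_{max}}
\newcommand\BXY{B\langle X,Y\rangle}
\newcommand\Mat{\operatorname{Mat}}
\newcommand\diag{\operatorname{diag}}
\newcommand\ind{\operatorname{ind}}
\newcommand\CAR{\operatorname{CAR}}
\newcommand\rank{\operatorname{rank}}

\theoremstyle{plain}
\newtheorem*{main}{Theorem}
\newtheorem{theorem}{Theorem}[section]
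\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\renewcommand\theenumi{\roman{enumi}}

\begin{document}

\title[Baum--Connes and the $M_4$-approximation property]{On the Baum--Connes conjecture for groups with the $M_4$-approximation property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Baum--Connes conjecture with coefficients for every countable group with the $M_4$-approximation property. This is the approximation property of Haagerup and Kraus, with Pisier's multipliers of order four in place of Herz--Schur multipliers. The approximating functions need not be positive definite or bounded in norm, and no geometric hypothesis is made. These groups include infinite Kazhdan groups, and they form a class closed under both extensions and measure equivalence. The finitely generated ones satisfy the quantitative Baum--Connes conjecture of Oyono-Oyono and Yu, uniformly in the coefficients.
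\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}

The Baum--Connes conjecture with coefficients \cite{BCH} asserts that, for a countable group $\Ga$ and a separable $\Ga$-$C^*$-algebra $A$, the assembly map
$$\mu_{\Ga,A}:K_*^{top}(\Ga;A)\longrightarrow K_*(A\rtr\Ga)$$
is an isomorphism. Oyono-Oyono and Yu \cite{OY} showed that for a finitely generated group it implies a quantitative version of itself, with bounds on propagation that do not depend on $A$. The conjecture fails for some groups containing expanders \cite{HLS}, and counterexamples without coefficients have recently been announced \cite{OA}. The main positive results rest on deformations of the trivial representation.
\begin{itemize}
\item Higson and Kasparov \cite{HK} use unitary representations to treat all groups with the Haagerup property.
\item Julg's approach to $Sp(n,1)$ uses uniformly bounded representations \cite{J,GJV}.
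\item Lafforgue \cite{L} uses representations of small exponential growth to treat hyperbolic groups.
\end{itemize}
The first method needs only an approximation property, but it is blocked by property (T). The other two get past property (T) by using the geometry of particular groups.
\medskip

Our aim is to show that an approximation property suffices, even when it involves no unitary representations. Pisier \cite{P} defined a decreasing sequence of dual Banach spaces $M_d(\Ga)$ of functions on $\Ga$, in which $M_2(\Ga)$ is the space of Herz--Schur multipliers. Following Vergara \cite{V1}, we say that $\Ga$ has the $M_d$-approximation property, or $M_d$-AP, if the constant function $1$ lies in the weak$^*$ closure of the finitely supported functions in $M_d(\Ga)$. For $d=2$ this is the approximation property (AP) of Haagerup and Kraus \cite{HaK}.

\begin{main}
Every countable group with the $M_4$-approximation property satisfies the Baum--Connes conjecture with coefficients.
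\end{main}

Amenable groups, groups acting properly on finite dimensional CAT(0) cube complexes and lattices of real rank one all have $M_4$-AP. The property passes to subgroups and to arbitrary extensions \cite{V1,V2}, and it is invariant under measure equivalence and $W^*$-equivalence \cite{B1}. So the conjecture holds for every group obtained from these examples by applying these operations in any order. For instance, it holds for every group measure equivalent to a braid group or to $\Z^2\rtimes SL_2(\Z)$. The latter group is not weakly amenable and does not have the Haagerup property.

The proof works with one projection $p$ over $A\rtr\Ga$ at a time. A factorization $\ph(x^{-1}y)=\langle\xi_y,\eta_x\rangle$ of a multiplier defines a non-selfadjoint Clifford algebra over $A\rtr\Ga$. We say that $\ph$ \emph{kills} $p$ if, for some factorization and after stabilization, the corner of this algebra cut by $p$ contains an odd invertible element. The function $1$ kills every projection. A finitely supported function kills no nonzero class in the obstruction to the conjecture. To connect these two facts, we show that if a bounded sequence in $M_4(\Ga)$ converges to a function that kills $p$, then one of its terms kills $p$. The difficulty is that the sequence imposes its own factorization on the limit. The main step, Theorem \ref{thm-change}, changes the factorization by an index argument.

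Several ingredients are borrowed. Clifford algebras of infinite dimensional Hilbert spaces entered the subject in \cite{HKT,HK}, and Section \ref{sec-unitary} is a variant of the Bott periodicity argument of those papers. The operator $Q$ below is the usual Koszul differential on supersymmetric Fock space; compare \cite{A2}. Lemma \ref{lem-quasicentral} combines the construction of quasicentral approximate units \cite{A1} with Kalton's test for weak convergence of compact operators \cite{Ka}. Lemma \ref{lem-local} is a form of operator norm localization \cite{CTWY}. We use the description of the assembly map given by Meyer and Nest \cite{MN}.

Section \ref{sec-mult} contains what we need about multipliers. In Section \ref{sec-kill} we define killing and show that the norms involved are computed locally. Section \ref{sec-fock} introduces the Koszul complex and the ideal in which its index lies. Section \ref{sec-change} deals with changes of factorization, and Section \ref{sec-unitary} with coefficients of unitary representations. The main theorem and its consequences are proved in Section \ref{sec-bc}. Section \ref{sec-comments} says what remains open, in particular for $d=2$.

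\section{Multipliers and their realizations}\label{sec-mult}

This section translates the $M_4$ condition into inequalities between seminorms on the group algebra. We use the following conventions.
\begin{itemize}
\item $\Ga$ is a countable group. Maps from $\Ga$ to a vector space are extended linearly to $\C\Ga$.
\item Inner products are linear in the first variable, and $\{S,T\}=ST+TS$.
\item A \emph{Hilbert seminorm} $h$ on $\C\Ga$ is one given by a positive semidefinite sesquilinear form. The associated Hilbert space is $H_h$.
\item A seminorm on $\C\Ga$ is \emph{invariant} if it is preserved by the maps $f\mapsto gf$, $g\in\Ga$.
\end{itemize}

\subsection{The spaces $M_d(\Ga)$}

\begin{definition}
Let $d\geq2$. A function $\ph:\Ga\to\C$ belongs to $M_d(\Ga)$ if there are Hilbert spaces $H_0,\ldots,H_d$ with $H_0=H_d=\C$ and bounded maps $\zeta_i:\Ga\to\mathcal L(H_i,H_{i-1})$ such that
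$$\ph(g_1\cdots g_d)=\zeta_1(g_1)\cdots\zeta_d(g_d)\qquad(g_1,\ldots,g_d\in\Ga).$$
Its norm is the infimum of $\prod_i\sup_g\|\zeta_i(g)\|$.
\end{definition}

The space $M_d(\Ga)$ is the dual of a completion of $\C\Ga$ \cite{P}. This predual is separable, and a weak$^*$ convergent sequence is bounded and converges pointwise.

A unitary representation is \emph{mixing} if all its coefficients vanish at infinity. Let $B_0(\Ga)$ be the set of coefficients of mixing representations. It is a linear subspace of $M_d(\Ga)$ containing the finitely supported functions.

The property $M_4$-AP implies AP \cite{V1}, and AP implies exactness \cite[Section 12.4]{BO}. We use two characterizations of exactness \cite[Section 5.1]{BO}: the functor $\rtr\Ga$ preserves short exact sequences, and $\Ga$ has property A.

\subsection{Realizations}

\begin{definition}\
\begin{enumerate}
\item A \emph{realization} of $\ph:\Ga\to\C$ is a triple $\rr=(H,\xi,\eta)$, where $H$ is a separable Hilbert space and $\xi,\eta:\Ga\to H$ are bounded maps with $\langle\xi_y,\eta_x\rangle=\ph(x^{-1}y)$.
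\item The realization is \emph{dominated} by a Hilbert seminorm $h$ if $\|\eta_g\|\leq1$ and $\|\xi(gf)\|\leq h(f)$ for all $g\in\Ga$ and $f\in\C\Ga$.
\item A Hilbert seminorm $h$ is \emph{tame} if there are a Hilbert seminorm $k$ and a constant $C$ such that
\begin{equation}\label{eq-tame}
h(gf)\leq k(f)\quad\text{and}\quad k(g)\leq C\qquad(g\in\Ga,\ f\in\C\Ga).
\end{equation}
\end{enumerate}
\end{definition}

The group need not act on $H$. The \emph{translate} of $\rr$ by $g$ is $\rr^g=(H,x\mapsto\xi_{gx},x\mapsto\eta_{gx})$. It realizes the same function and is dominated by the same seminorms. The \emph{Gram matrix} of $\rr$ is the matrix of all inner products between the vectors $\xi_x$ and $\eta_x$.

\begin{lemma}\label{lem-chain}
If $\|\ph\|_{M_4(\Ga)}<C$, then there are Hilbert seminorms $h$ and $k$ satisfying \eqref{eq-tame} and a realization of $\ph$ dominated by $h$.
\end{lemma}
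\begin{proof}
Choose a factorization with $\|\zeta_i(g)\|\leq1$ for $i\leq3$ and $\|\zeta_4(g)\|\leq C$. For $0\leq j\leq3$, say that $v\in H_j$ represents $f\in\C\Ga$ if
$$\zeta_1(g_1)\cdots\zeta_j(g_j)v=\ph(g_1\cdots g_jf)\qquad(g_1,\ldots,g_j\in\Ga).$$
The vector $\zeta_4(f)$ represents $f$. If $v\in H_j$ represents $f$, then $\zeta_j(g)v$ represents $gf$. So the vectors of $H_j$ representing $f$ form a coset of a fixed closed subspace, and this coset depends linearly on $f$. Its quotient norm $q_j(f)$ is a Hilbert seminorm, and
$$q_0(f)=|\ph(f)|,\qquad q_{j-1}(gf)\leq q_j(f),\qquad q_3(g)\leq C.$$
Take $k=q_3$, $h=q_2$ and $H=H_{q_1}$. Let $\xi_y$ be the class of $y$, and let $\eta_x$ be the Riesz vector of the functional $f\mapsto\ph(x^{-1}f)$.
\end{proof}

\subsection{Almost equivariant maps of finite rank}

\begin{lemma}\label{lem-quasicentral}
Let $h$ be a Hilbert seminorm, let $h^-$ and $h^+$ be invariant seminorms, and let $\ph$ be a functional with $|\ph|\leq h^-\leq h\leq h^+$. Let $V$ be the Banach space of $h^+$-bounded functionals on $\C\Ga$. For every finite $S\subset\Ga$ and every $\eps>0$ there is a map
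$$\Pi:\C\Ga\to\C\Ga,\qquad \Pi f=\sum_{i=1}^m\ell_i(f)f_i\qquad(\ell_i\in V,\ f_i\in\C\Ga),$$
such that for all $f\in\C\Ga$ and $g\in S$:
\begin{enumerate}
\item $h^-(\Pi f)\leq h^+(f)$;
\item $h^-\big(g\Pi(g^{-1}f)-\Pi f\big)\leq\eps h^+(f)$;
\item $|\ph(\Pi f)-\ph(f)|\leq\eps h^+(f)$.
\end{enumerate}
\end{lemma}
\begin{proof}
By the Gram--Schmidt process, $H_h$ has an orthonormal basis represented by elements $f_1,f_2,\ldots$ of $\C\Ga$. Put $\Pi_jf=\sum_{i\leq j}\langle f,f_i\rangle_hf_i$. Every convex combination of the $\Pi_j$ satisfies (i).

A functional $\psi$ with $|\psi|\leq h^-$ is given by a vector of $H_h$. Hence $\psi\circ\Pi_j\to\psi$ in the norm of $V$. In particular, (iii) holds for all convex combinations of the $\Pi_j$ with $j$ large. Since $h^-$ and $h^+$ are invariant, we also have $\psi\circ g\Pi_jg^{-1}\to\psi$ in $V$ for every $g$.

Let $\Omega$ be the product of the unit ball of $V^*$ with $\{\psi:|\psi|\leq h^-\}$. It is compact for the weak$^*$ topologies. A map $T=\sum\ell_i(\cdot)f_i$ of the form above defines a continuous function
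$$(z,\psi)\longmapsto z(\psi\circ T)=\sum z(\ell_i)\psi(f_i)$$
on $\Omega$, whose supremum norm is the norm of $T$ from $h^+$ to $h^-$. The functions defined by $g\Pi_jg^{-1}-\Pi_j$ are uniformly bounded and tend to $0$ pointwise. By dominated convergence, they tend to $0$ weakly in $C(\Omega)$. Mazur's theorem in $C(\Omega)^S$ now gives a convex combination of the $\Pi_j$, with all $j$ as large as we like, that satisfies (ii).
\end{proof}

\section{Projections killed by a multiplier}\label{sec-kill}

In this section and the next two, $A$ is a unital $\Ga$-$C^*$-algebra, faithfully and unitally represented on $H_A$. We let $B=A\rtr\Ga$ act on $\ell^2(\Ga,H_A)$ by
$$(a\zeta)(x)=x(a)\zeta(x),\qquad(\rho_g\zeta)(x)=\zeta(xg).$$
An operator on a space $\ell^2(\Ga,H)$ is \emph{diagonal} if it acts pointwise in $x\in\Ga$.

\subsection{Definition and elementary properties}

Let $\Lambda(H)$ be the antisymmetric Fock space of $H$, with creation operators $a^*(v)$ and their adjoints $a(v)$. Let $\BXY$ be the algebraic unital free product of $B$ with the free algebra on $X$ and $Y$. We grade it by declaring $B$ even and $X,Y$ odd.

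A pair of bounded maps $\xi,\eta:\Ga\to H$ defines a representation of $\BXY$ on $\ell^2(\Ga,H_A\otimes\Lambda(H))$. Here $X$ and $Y$ are diagonal, and act at $x$ by $a^*(\xi_x)$ and $a(\eta_x)$. For a realization $\rr$ we call this representation $\pi_\rr$. For $f\in\C\Ga$ put $X(f)=\sum_gf(g)\rho_gX\rho_g^{-1}$. This element acts at $x$ by $a^*(\xi(xf))$, so that under $\pi_\rr$ we have
\begin{equation}\label{eq-clifford}
X(f)^2=Y^2=0,\qquad\{X(f),Y\}=\ph(f).
\end{equation}

\begin{definition}\label{def-kill}
Let $p\in\Mat_n(B)$ be a projection, let $\ph\neq0$, and let $\cR$ be a nonempty uniformly bounded set of realizations of $\ph$. We say that $\cR$ \emph{kills} $p$ if, for some $p'=\diag(p,I_l)$, there are odd elements $u,v\in p'\Mat_{n+l}(\BXY)p'$ such that
$$\sup_{\rr\in\cR}\ \max\big(\|\pi_\rr(uv-p')\|,\|\pi_\rr(vu-p')\|\big)<1.$$
The function $\ph$ \emph{kills} $p$ if it is nonzero and some single realization of it kills $p$.
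\end{definition}

Let $\cB_\cR$ be the norm closure of the image of $\bigoplus_{\rr\in\cR}\pi_\rr$. It is graded by the parity operator of the Fock spaces. The set $\cR$ kills $p$ exactly when some corner $p'\Mat_{n+l}(\cB_\cR)p'$ contains an odd invertible element.

\begin{example}\label{ex-one}
The constant function $1$ kills every projection. Indeed, take $H=\C$ and $\xi=\eta=1$. Then $X+Y$ acts as an involution commuting with $B$, and we may take $u=v=p(X+Y)p$.
\end{example}

\begin{remark}\label{rem-elementary}
Let $w$ be a matrix over $\BXY$.
\begin{enumerate}
\item The operator representing $w$ depends norm continuously on $(\xi,\eta)$, for the supremum norm.
\item Enlarging $H$ replaces the representation by a multiple of itself, so it does not change norms.
\item Replace $H$ by the closed span $H_1$ of the $\xi_x$, and $\eta_x$ by its projection on $H_1$. This restricts the representation to an invariant subspace, so it does not increase norms.
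\end{enumerate}
\end{remark}

\begin{lemma}\label{lem-source}
Suppose that $\ph$ kills $p$, and let $k$ be a Hilbert seminorm that is bounded on $\Ga$. Then there are $t>0$ and a realization $(H,\xi,\eta)$ of $\ph$ that kills $p$, such that $\xi(\C\Ga)$ is dense in $H$ and $t\,k(f)\leq\|\xi(f)\|$ for all $f$.
\end{lemma}
\begin{proof}
Let $(H^0,\xi^0,\eta^0)$ kill $p$, and let $\iota:\Ga\to H_k$ be the canonical map. By (i) and (ii) of Remark \ref{rem-elementary}, the realization $(H^0\oplus H_k,\xi^0\oplus t\iota,\eta^0\oplus0)$ kills $p$ when $t$ is small. Now apply (iii).
\end{proof}

\subsection{Localization of the norm}

\begin{lemma}\label{lem-local}
Assume that $\Ga$ is exact. Let $(\rr_j)$ be a uniformly bounded sequence of realizations, let $w$ be a matrix over $\BXY$, and let $\eps>0$. Then there are elements $g_j\in\Ga$ and a realization $\rr$ on $\ell^2$ such that:
\begin{enumerate}
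\item along a subsequence, the Gram matrices of the $\rr_j^{g_j}$ converge entrywise to that of $\rr$;
\item $\|\pi_\rr(w)\|\geq\liminf_j\|\pi_{\rr_j}(w)\|-\eps$.
\end{enumerate}
\end{lemma}
\begin{proof}
We may approximate the elements of $B$ occurring in $w$ by finitely supported ones, with an error that is uniform over realizations with the given bound. So assume that they are finitely supported. For such a realization we then have $\pi_\rr(w)=\sum_{s\in S}W_s\rho_s$, where the $W_s$ are diagonal. The finite set $S$ and a bound on the $\|W_s\|$ do not depend on $\rr$.

Let $\delta>0$. Property A gives a finite set $F\subset\Ga$ and functions $\beta_g:\Ga\to[0,1]$, supported in $gF$, such that
$$\sum_g\beta_g^2=1,\qquad\sum_g\beta_g(x)\beta_g(xs)\geq1-\delta\quad(x\in\Ga,\ s\in S).$$
For small $\delta$, the operator $\sum_g\beta_g\pi_\rr(w)\beta_g$ is within $\eps/2$ of $\pi_\rr(w)$. Therefore
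$$\|\pi_\rr(w)\|\leq\sup_g\|1_{gF}\pi_\rr(w)1_{gF}\|+\eps/2.$$
The compression to $gF$ is a finite matrix over the spatial tensor product $A\otimes\mathcal L(\Lambda(H))$. Applying the automorphism $g^{-1}$ of $A$ shows that its norm is $\|1_F\pi_{\rr^g}(w)1_F\|$. This number is a continuous function of a fixed finite block of the Gram matrix of $\rr^g$. To see this, realize the finitely many vectors involved by the square root of that block and argue as in Remark \ref{rem-elementary}.

For each $\rr_j$, choose $g_j$ attaining the supremum within $\eps/2$. Pass to a subsequence along which the Gram matrices of the $\rr_j^{g_j}$ converge. The limit is positive semidefinite, so it is the Gram matrix of a realization $\rr$ on $\ell^2$. This realization satisfies (ii).
\end{proof}

\section{The Koszul complex on Fock space}\label{sec-fock}

We shall identify the class of a projection with the index of a Koszul complex. That index lies in the $K$-theory of an ideal larger than the compact operators, and we must check that no information is lost there.

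\subsection{The Koszul differential}

Let $\FF(H)=\operatorname{Sym}(H)\otimes\Lambda(H)$, where $\operatorname{Sym}(H)$ is the symmetric Fock space, with creation and annihilation operators $b^*(v)$ and $b(v)$. Thus
$$[b(w),b^*(v)]=\{a(w),a^*(v)\}=\langle v,w\rangle.$$
Let $N_b$ and $N_f$ be the number operators of the two factors, and let $N=N_b+N_f$. Write $P_n$ and $P_{\leq n}$ for the spectral projections of $N$. For an orthonormal basis $(e_i)$, put
$$Q=\sum_ia^*(e_i)b(e_i),\qquad Q^*=\sum_ib^*(e_i)a(e_i).$$
These operators do not depend on the basis. They preserve each eigenspace of $N$, and they satisfy
\begin{equation}\label{eq-Q}
\begin{gathered}
Q^2=0,\qquad\{Q,Q^*\}=N,\qquad\{Q,a^*(v)\}=[Q,b(v)]=0,\\
\{Q,a(v)\}=b(v),\qquad[Q,b^*(v)]=a^*(v),
\end{gathered}
\end{equation}
together with the adjoint relations. All computations with unbounded operators take place on the algebraic sum of the eigenspaces of $N$. We put $\kappa=(-1)^{N_b}$ and $\sigma=(-1)^{N_f}$. Both anticommute with $Q$ and $Q^*$.

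\subsection{Operators with finitely many particles}\label{subsec-J}

Suppose that we are given the following data.
\begin{itemize}
\item A separable Hilbert space $H$, and two sets $\cV,\cW$ of bounded maps $\Ga\to H$ that are stable under right translations. We require that $\langle v_x,w_x\rangle$ be independent of $x$ for all $v\in\cV$ and $w\in\cW$.
\item A unital algebra $\cD_0$ of operators on a space $\ell^2(\Ga,H_0)$, generated by the $\rho_g$ and some bounded diagonal operators. Its norm closure is $\cD$.
\end{itemize}
We work on $\ell^2(\Ga,H_0\otimes\FF(H\oplus\ell^2))$. For $v\in\cV$ and $w\in\cW$ we have diagonal \emph{creation operators} $a^*(v),b^*(v)$ and \emph{annihilation operators} $a(w),b(w)$. Let $\cU$ be the algebra generated by $Q$, $Q^*$ and all functions of $(N_b,N_f)$. It commutes with $\cD_0$. Let $\cP$ be the algebra generated by $\cD_0$, $\cU$ and the creation and annihilation operators.

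By \eqref{eq-Q} and the assumptions on $\cV$ and $\cW$, every element of $\cP$ is a finite sum of products
\begin{equation}\label{eq-normal}
(\text{creation operators})\cdot Ud\cdot(\text{annihilation operators}),\qquad U\in\cU,\ d\in\cD_0.
\end{equation}
Let $J_n$ be the norm closure of $P_{\leq n}\cP P_{\leq n}$, and let $J$ be the closure of $\bigcup_nJ_n$. Let $\cA$ be the closure of the algebra of bounded operators in $\cP$. Each element of $\cP$ changes $N$ by a bounded amount, so $J$ is an ideal of $\cA$. It contains the functions of $N$ that vanish at infinity. By \eqref{eq-normal} we have $J_0=\cD P_0$.

\begin{proposition}\label{prop-descent}
The homomorphism $d\mapsto dP_0$ induces an injection $K_0(\cD)\to K_0(J)$.
\end{proposition}
\begin{proof}
By continuity of $K$-theory, it is enough to show that $K_0(J_{n-1})\to K_0(J_n)$ is injective for $n\geq1$. Put $e=P_{\leq n-1}$, so that $J_{n-1}=eJ_ne$. Let $I$ be the closed ideal of $J_n$ generated by $e$. Let $S$ be the closed span of $P_n\cU\cD_0$, which is an algebra with unit $P_n$. If a product \eqref{eq-normal} contains a creation or an annihilation operator, then its compression by $P_{\leq n}$ lies in $I$. Hence $I+S$ is dense in $J_n$.

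All generators of $\cP$ preserve the number of particles in the summand $\ell^2$. So $J_n$ preserves the subspace $\ell^2(\Ga,H_0\otimes P_n\FF(\ell^2))$. Restriction to this subspace is a contractive homomorphism that vanishes on $e$, and thus on $I$. It is isometric on $S$, because a unitary $\ell^2\cong H\oplus\ell^2$ intertwines the two actions of $\cU$. It follows that $J_n=I\oplus S$.

Let $p_1,p_2\in\Mat_k(J_{n-1})$ be idempotents with the same class in $K_0(J_n)$. For some $m$ there is an isomorphism of right modules
$$W=\begin{pmatrix}W_{11}&W_{12}\\W_{21}&W_{22}\end{pmatrix}:p_1J_n^k\oplus J_n^m\longrightarrow p_2J_n^k\oplus J_n^m.$$
Since $p_1$ and $p_2$ vanish modulo $I$, the block $W_{22}$ is invertible modulo $I$. After multiplying by an invertible matrix over $S+\C e$, we may assume that $W_{22}\in1+\Mat_m(I)$. After a small perturbation, we may assume that $W_{22}=1+\alpha\beta$ with $\alpha\in\Mat_{m,l}(J_ne)$ and $\beta\in\Mat_{l,m}(eJ_n)$. Consider
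$$\begin{pmatrix}W_{11}&W_{12}&0\\W_{21}&1&\alpha\\0&-\beta&e\end{pmatrix}:p_1J_n^k\oplus J_n^m\oplus(eJ_n)^l\longrightarrow p_2J_n^k\oplus J_n^m\oplus(eJ_n)^l.$$
Its Schur complement with respect to the last diagonal entry is $W$, so it is invertible. Its Schur complement with respect to the middle entry is therefore an isomorphism $p_1J_n^k\oplus(eJ_n)^l\to p_2J_n^k\oplus(eJ_n)^l$. This isomorphism and its inverse are matrices over $eJ_ne$. Thus $[p_1]=[p_2]$ in $K_0(J_{n-1})$.
\end{proof}

\subsection{The index}\label{subsec-index}

Let $J$ be a closed ideal in a unital Banach algebra $\cA$. Let $p$ be an idempotent and $\kappa,\omega$ involutions in $\cA$, all commuting. Write $\kappa_\pm=(1\pm\kappa)/2$, and likewise for other involutions.

We call $F\in p\cA p$ \emph{Fredholm} if it anticommutes with $\kappa$, commutes with $\omega$, and is invertible in $p\cA p$ modulo $J$. Such an $F$ maps $p\omega_\pm\kappa_+$ to $p\omega_\pm\kappa_-$ invertibly modulo $J$. It therefore has two indices $\ind_\pm F\in K_0(J)$, with the following standard properties.
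\begin{enumerate}
\item They are constant along norm continuous paths of Fredholm elements. They depend only on $F$ modulo $J$, and they are compatible with enlarging $J$.
\item If $U$ is invertible in $p\cA p$, commutes with $\kappa$ and anticommutes with $\omega$, then $\ind_+(U^{-1}FU)=\ind_-F$.
\item Let $P\in J$ be an idempotent commuting with $p,\kappa,\omega$ and $F$, such that $\kappa P=P$. If $F$ is invertible in the corner cut by $p(1-P)$, then $\ind_\pm F=[p\omega_\pm P]$.
\end{enumerate}

\section{Change of realization}\label{sec-change}

This section is devoted to the following result.

\begin{theorem}\label{thm-change}
Suppose that $\ph$ kills $p$. Let $h$ be a tame Hilbert seminorm, and let $\cR$ be a nonempty set of realizations of $\ph$ dominated by $h$. Then $\cR$ kills $p$.
\end{theorem}

We couple the Koszul complex of a realization that kills $p$ to the Clifford operators of $\cR$. The coupling does not change the index, but it makes the given odd invertible element almost commute with the differential.

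\subsection{The setting}

Choose $k$ as in \eqref{eq-tame}, and then $t$ and $\rr=(H,\xi,\eta)$ as in Lemma \ref{lem-source}. Let $p',u,v$ be as in Definition \ref{def-kill} for $\rr$. Replacing $p$ by $p'$ and $A$ by a matrix algebra over $A$, we may assume that $p=p'\in B$. Put
$$h^+(f)=\sup_gh(gf),\qquad h^-(f)=\sup\{\|\xi'(gf)\|:g\in\Ga,\ (H',\xi',\eta')\in\cR\}.$$
These seminorms are invariant, and
$$|\ph(f)|\leq h^-(f)\leq h(f)\leq h^+(f)\leq t^{-1}\|\xi(f)\|.$$
For $\ell$ in the space $V$ of Lemma \ref{lem-quasicentral}, define $\theta^\ell:\Ga\to H$ by
$$\langle\xi(f),\theta^\ell_x\rangle=\ell(x^{-1}f).$$
Then $\|\theta^\ell_x\|\leq t^{-1}\|\ell\|$. Since $\xi(\C\Ga)$ is dense, we have $\theta^\ph=\eta$. The sets
$$\cV=\{x\mapsto\xi(xf):f\in\C\Ga\},\qquad\cW=\{\theta^\ell:\ell\in V\}$$
satisfy the conditions of Section \ref{subsec-J}, because $\langle\xi(xf),\theta_x^\ell\rangle=\ell(f)$.

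Let $H_0=H_A\otimes\big(\bigoplus_\cR\Lambda(H')\big)\otimes\C^2$. The algebra $\cB_\cR$ acts on $\ell^2(\Ga,H_0)$, trivially on the factor $\C^2$. Denote the images of $X$, $X(f)$ and $Y$ by $X'$, $X'(f)$ and $Y'$. Let $\nu$ be the parity operator of $\bigoplus_\cR\Lambda(H')$ tensored with $\diag(1,-1)$. Let $\cD_0$ be generated by $A$, the $\rho_g$, $X'$, $Y'$ and $\nu$. Conjugation by the flip of $\C^2$ fixes $\cB_\cR$ and changes the sign of $\nu$, so
\begin{equation}\label{eq-D}
\cD=\cB_\cR\oplus\cB_\cR\,\nu.
\end{equation}
These data define algebras $J\subset\cA$ as in Section \ref{subsec-J}. We put $\omega=(-1)^N\nu$.

For $c>0$, define a homomorphism $\tilde\pi:\BXY\to\cA$ that is the identity on $B$ and satisfies
$$\tilde\pi(X)=a^*(\xi),\qquad\tilde\pi(Y)=a(\eta)-c^{-1}\sigma Y'.$$
As $c\to\infty$, it converges pointwise in norm to a multiple of $\pi_\rr$. Fix $c$ so large that $\tilde\pi(uv-p)$ and $\tilde\pi(vu-p)$ have norm less than $1$. Then
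$$U=\kappa\,\tilde\pi(u)$$
is invertible in $p\cA p$. It commutes with $\kappa$ and anticommutes with $\omega$. All of these objects are now fixed.

\subsection{The coupled differential}

Take finite sets $S\subset\Ga$ increasing to $\Ga$ and numbers $\eps$ decreasing to $0$. For each term of this sequence choose $\Pi=\sum_{i=1}^m\ell_i(\cdot)f_i$ as in Lemma \ref{lem-quasicentral}, and a number $L\geq2m+2$, in such a way that $L\to\infty$. We omit the index of the sequence, and write $o(1)$ for operators whose norm tends to $0$ along it. For $s\in[0,1]$ put
$$R=\sum_{i=1}^m\sigma X'(f_i)\,b(\theta^{\ell_i}),\qquad\chi=(N+L)^{-1/2},\qquad D_s=(Q+scR)\chi,\qquad E=Q^*\chi.$$
The operators $D_s$ and $E$ anticommute with $\kappa$ and commute with $\omega$. Moreover $E$ commutes with $B$, and $\|E\|\leq1$.

\begin{lemma}\label{lem-estimates}
The following hold uniformly in $s\in[0,1]$.
\begin{enumerate}
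\item $\|R\chi\|\leq1/t$. In particular $D_s\in\cA$ and $\|D_s\|\leq1+c/t$.
\item $[D_s,y]=o(1)$ for every $y\in B$.
\item $D_s^2=o(1)$.
\item $\{D_s,E\}-1\in J$.
\item $[D_1,U]=o(1)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Fix $(H',\xi',\eta')\in\cR$, and write $a'$ for the annihilation operators on $\Lambda(H')$. To a finite rank operator $T=\sum\langle\cdot,w_i\rangle v_i$ from $H$ to $H'$, attach $R(T)=\sum\sigma a'^*(v_i)b(w_i)$. This depends linearly on $T$. For a singular value decomposition $T=\sum\tau_i\langle\cdot,w_i\rangle v_i$, the commutation relations give
$$\{R(T),R(T)^*\}=\sum\tau_i^2\big(a'^*(v_i)a'(v_i)+b^*(w_i)b(w_i)\big)\leq\|T\|^2(\rank T+N).$$
Hence $\|R(T)\chi\|\leq\|T\|$ whenever $\rank T\leq L$.

On the summand under consideration, $R$ acts at $x$ by $R(T_x)$, where
$$T_x\xi(f)=\xi'\big(x\Pi(x^{-1}f)\big).$$
By Lemma \ref{lem-quasicentral}, $\|T_x\|\leq1/t$ and $\|T_{xg}-T_x\|\leq\eps/t$ for $g\in S$. The first bound proves (i). The second shows that $[D_s,\rho_g]=o(1)$ for each $g$. Since $D_s$ commutes with $A$ and is uniformly bounded, (ii) follows.

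Put $\chi_-=(N+L-1)^{-1/2}$. As $R$ lowers $N$ by one, $\chi R=R\chi_-$. Write $\chi_-=\chi(1+\delta)$. Then $\delta$ is a function of $N$ that vanishes at infinity and has norm $O(1/L)$. By (i), the operators $QR\chi^2$ and $Q^*R\chi^2$ have norm at most $1/t$. We have $Q^2=R^2=\{Q,R\}=0$, so
$$D_s^2=sc\,QR\chi^2\delta.$$
This proves (iii). Similarly,
$$\{D_s,E\}-1=-L\chi^2+sc\,\{R,Q^*\}\chi^2+sc\,Q^*R\chi^2\delta.$$
The operator $\{R,Q^*\}=\sum\sigma X'(f_i)a(\theta^{\ell_i})$ is bounded. So each term is the product of an element of $\cA$ with a function of $N$ vanishing at infinity. This proves (iv).

For (v), relations \eqref{eq-clifford} and \eqref{eq-Q} give
\begin{align*}
\{Q+cR,\tilde\pi(X)\}&=0,\\
\{Q+cR,\tilde\pi(Y)\}&=b(\eta)-\sum_i\ph(f_i)b(\theta^{\ell_i})=b(\theta^{\ph-\ph\circ\Pi}).
\end{align*}
By Lemma \ref{lem-quasicentral}(iii), $\|b(\theta^{\ph-\ph\circ\Pi})\chi\|\leq\eps/t$. Let $Z$ be $\tilde\pi(X)$ or $\tilde\pi(Y)$. It is a sum of fixed bounded operators that shift $N$ by $0$ or $\pm1$, so $\chi^{-1}Z\chi=Z+o(1)$. Therefore
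$$\{D_1,Z\}=\{Q+cR,Z\}\chi+D_1(Z-\chi^{-1}Z\chi)=o(1).$$
Since $u$ is odd, this and (ii) give $\{D_1,\tilde\pi(u)\}=o(1)$. As $D_1$ anticommutes with $\kappa$, we obtain (v).
\end{proof}

\subsection{Proof of Theorem \ref{thm-change}}

We may assume that $p\neq0$. Let $U^{-1}$ be the inverse of $U$ in $p\cA p$, and put $\lambda=\frac12(\|U\|\|U^{-1}\|)^{-2}$. For $r,s\in[0,1]$ define
$$E_r=(1-r)pE+rU^{-1}EU,\qquad F_{s,r}=pD_sp+\lambda E_r.$$
Then $\lambda\|E_r\|^2\leq1/2$. By Lemma \ref{lem-estimates}(ii) and (iii), $(pD_sp)^2=o(1)$. By (iv), $\{pD_sp,E_0\}\equiv p$ modulo $J$. By (v), $\{pD_1p,E_1\}\equiv p+o(1)$ modulo $J$. Consequently, if $r=0$ or $s=1$, then
$$F_{s,r}^2\equiv\lambda(p+\lambda E_r^2)+o(1)\pmod J,$$
uniformly in $r$ and $s$. Far enough along the sequence, all these $F_{s,r}$ are therefore Fredholm, and their inverses modulo $J$ are uniformly bounded.

By (v) again, $F_{1,1}-U^{-1}F_{1,0}U=o(1)$. So the segment joining these two elements eventually consists of Fredholm elements too. It follows that
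$$\ind_+F_{0,0}=\ind_+F_{1,0}=\ind_+F_{1,1}=\ind_+(U^{-1}F_{1,0}U)=\ind_-F_{1,0}=\ind_-F_{0,0}.$$
Now $F_{0,0}=p(Q+\lambda Q^*)\chi$ has square $\lambda pN\chi^2$, so it is invertible on $p(1-P_0)$. Thus $\ind_\pm F_{0,0}=[p\nu_\pm P_0]$. Proposition \ref{prop-descent} gives
$$[p\nu_+]=[p\nu_-]\quad\text{in }K_0(\cD).$$
Hence $\diag(p\nu_+,I_j)$ and $\diag(p\nu_-,I_j)$ are equivalent idempotents over $\cD$ for some $j$.

Choose $g$ with $\ph(g)\neq0$. By \eqref{eq-clifford}, $X'(g)+Y'$ is odd and invertible, so $\nu_+$ and $\nu_-$ are equivalent. Since $1=\nu_++\nu_-$, it follows that $p''\nu_+$ and $p''\nu_-$ are equivalent, where $p''=\diag(p,I_{2j})$. By \eqref{eq-D}, the equivalence and its inverse have the form $u''\nu_+$ and $v''\nu_-$, with $u''$ and $v''$ odd elements of $p''\Mat_{1+2j}(\cB_\cR)p''$. The sum in \eqref{eq-D} is direct, so $v''u''=u''v''=p''$. Thus $\cR$ kills $p$.\qed

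\section{Coefficients of mixing representations}\label{sec-unitary}

A separable $\Ga$-$C^*$-algebra is \emph{weakly contractible} if it is $KK^F$-equivalent to $0$ for every finite subgroup $F$ of $\Ga$. In this section $\Ga$ is exact, $A_0$ is weakly contractible, $A=A_0^+$ is its unitization, and $B=A\rtr\Ga$. By split exactness, $K_0(A_0\rtr\Ga)$ is a direct summand of $K_0(B)$.

\begin{theorem}\label{thm-unitary}
Let $p$ be a projection over $B$ such that $[p]-[I_k]$ lies in $K_0(A_0\rtr\Ga)$. If some $\ph\in B_0(\Ga)$ kills $p$, then $[p]=[I_k]$.
\end{theorem}

\subsection{A Toeplitz algebra}

Write $\ph(g)=\langle gv,w\rangle$ for a mixing representation on $H$ with cyclic vector $v$, where $\|w\|\leq1$. Let $\Ga$ act trivially on $\ell^2$, and hence unitarily on $\FF(H\oplus\ell^2)$. In this section we put
$$\chi=(N+1)^{-1/2},\qquad F=(Q+Q^*)\chi,\qquad\omega=(-1)^N.$$
Let $\cT$ be the $C^*$-algebra generated by the invariant operators $F,\chi,\kappa,\omega$ and by the operators $a(y)$ and $b(y)\chi$ for $y\in H$. It is a separable $\Ga$-$C^*$-algebra. It contains the nuclear algebra $\CAR(H)$ generated by the $a(y)$.

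Let $\cJ$ be the closed ideal generated by $\chi$. It is the closure of $\bigcup_nP_{\leq n}\cT P_{\leq n}$. Let $\cI$ be the closed ideal generated by $\cJ$ and the elements $z_g=b(gv)\chi$. Since $v$ is cyclic, $\cI$ contains every $b(y)\chi$. So by \eqref{eq-Q}, the operator $F$ anticommutes modulo $\cI$ with all odd elements of $\CAR(H)$.

\begin{lemma}\label{lem-proper}
We have $K_*\big((A_0\tm\cI/\cJ)\rtr\Ga\big)=0$.
\end{lemma}
\begin{proof}
Modulo $\cJ$, each $z_g$ anticommutes with $\kappa$ and $\omega$, and commutes with the other generators and their adjoints. So the elements $t_g=z_g^*z_g$ are central in $\cT/\cJ$. Let $Z\subset[0,\|v\|^2]^\Ga$ be their joint spectrum. Then $\cT/\cJ$ is a $\Ga$-$C(Z)$-algebra, and $\cI/\cJ$ is its restriction to $Z\setminus\{0\}$.

Fix $\delta>0$, and let $m$ be the number of elements $g$ with $|\langle gv,v\rangle|>\delta/2$. For a finite set $S\subset\Ga$, the Gram matrix of $(gv)_{g\in S}$ has norm at most $m\|v\|^2+|S|\delta/2$. The operator $\sum_{g\in S}b^*(gv)b(gv)$ is at most this norm times $N$. Hence
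$$\sum_{g\in S}t_g\leq m\|v\|^2+|S|\delta/2.$$
So a point of $Z$ has at most $2m\|v\|^2/\delta$ coordinates greater than $\delta$.

Let $Z_{\delta,j}$ be the set of points with at least $j$ coordinates greater than $\delta$. It is open and invariant, and it is empty for large $j$. For $j\geq1$, the set of such coordinates is a locally constant equivariant function on $Z_{\delta,j}\setminus Z_{\delta,j+1}$. Its values are nonempty finite subsets of $\Ga$, and these have finite stabilizers. The corresponding subquotient of $\cT/\cJ$ is therefore a direct sum of algebras $\operatorname{Ind}_G^\Ga C$ with $G$ finite.

By Green's imprimitivity theorem, $(A_0\tm\operatorname{Ind}_G^\Ga C)\rtr\Ga$ is Morita equivalent to $(A_0\tm C)\rtimes G$. This algebra has zero $K$-theory, since $A_0$ is $KK^G$-equivalent to $0$. By exactness and the six-term sequence, the assertion holds for the restriction of $\cT/\cJ$ to $Z_{\delta,1}$. These sets increase to $Z\setminus\{0\}$ as $\delta\to0$, and we conclude by continuity of $K$-theory.
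\end{proof}

\subsection{Proof of Theorem \ref{thm-unitary}}

The seminorm $h(f)=\|fv\|$ is invariant, hence tame. It dominates the realization $\rr=(H,x\mapsto xv,x\mapsto xw)$. By Theorem \ref{thm-change}, $\rr$ kills $p$. The image of $\pi_\rr$ lies in the regular representation of $(A\otimes\CAR(H))\rtr\Ga$. After stabilizing $p$ and increasing $k$, we thus get an odd invertible element $u$ in the corner cut by $p$ of a matrix algebra over $(A\otimes\CAR(H))\rtr\Ga$.

For a $\Ga$-$C^*$-algebra $C$, write $C^\sharp=(A\tm C)\rtr\Ga$. Since $\CAR(H)$ is nuclear, $u$ defines a matrix over $\cT^\sharp$. The invariant element $F$ commutes with $B$, and $F^2=1-\chi^2$. So $pF$ is Fredholm with respect to $\cJ^\sharp$, with
$$\ind_+(pF)=[pP_0],\qquad\ind_-(pF)=0.$$
The element $\kappa u$ commutes with $\kappa$, anticommutes with $\omega$, and commutes with $pF$ modulo $\cI^\sharp$. By Section \ref{subsec-index}, the two indices agree in $K_0(\cI^\sharp)$. Hence $[pP_0]=0$ in this group. The same argument applies to $I_k$, with $u=a(v)+a^*(v)$.

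Let $y\in K_0((A_0\tm\cJ)\rtr\Ga)$ be the image of $[p]-[I_k]$ under tensoring with $P_0$. We have shown that $y$ vanishes in $K_0(\cI^\sharp)$. It therefore vanishes in the direct summand $K_0((A_0\tm\cI)\rtr\Ga)$. By Lemma \ref{lem-proper} and the six-term sequence, $y=0$.

Finally, apply Section \ref{subsec-J} with $\cD=B$, and with $\cV=\cW$ the set of orbit maps of vectors of $H$. The regular representation on $\ell^2(\Ga,H_A\otimes\FF(H\oplus\ell^2))$ maps $\cJ^\sharp$ into the resulting algebra $J$. Thus $[pP_0]=[I_kP_0]$ in $K_0(J)$, and Proposition \ref{prop-descent} gives $[p]=[I_k]$.\qed

\section{The Baum--Connes conjecture}\label{sec-bc}

We now combine the preceding results and derive their consequences.

\subsection{The main theorem}

\begin{proposition}\label{prop-limit}
Let $\Ga$ be exact, let $A$ be a unital $\Ga$-$C^*$-algebra, and let $p$ be a projection over $A\rtr\Ga$. Let $(\ph_j)$ be a bounded sequence in $M_4(\Ga)$ converging pointwise to $\ph$. If $\ph$ kills $p$, then so does some $\ph_j$.
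\end{proposition}
\begin{proof}
Since $\ph\neq0$, we may assume that all $\ph_j$ are nonzero. Lemma \ref{lem-chain} gives realizations $\rr_j$ of $\ph_j$ and seminorms $h_j,k_j$, with a common constant $C$. Pass to a subsequence along which $h_j\to h$ and $k_j\to k$ pointwise. Then $h$ and $k$ are Hilbert seminorms satisfying \eqref{eq-tame}, so $h$ is tame.

Let $\cR$ be the set of all realizations of $\ph$ on $\ell^2$ that are dominated by $h$. It contains every realization on $\ell^2$ whose Gram matrix is a subsequential limit of those of translates $\rr_j^{g_j}$. In particular it is nonempty. By Theorem \ref{thm-change} it kills $p$, say by means of $p',u,v$. Put $w=\diag(uv-p',vu-p')$. Lemma \ref{lem-local} gives
$$\liminf_j\|\pi_{\rr_j}(w)\|\leq\sup_{\rr\in\cR}\|\pi_\rr(w)\|<1.$$
Hence some $\rr_j$ kills $p$.
\end{proof}

\begin{theorem}\label{thm-main}
Let $\Ga$ be a countable exact group. Assume that the constant function $1$ lies in the weak$^*$ closure of $B_0(\Ga)$ in $M_4(\Ga)$. Then $\mu_{\Ga,A}$ is an isomorphism for every separable $\Ga$-$C^*$-algebra $A$. In particular, this holds for every countable group with $M_4$-AP.
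\end{theorem}
\begin{proof}
Meyer and Nest \cite{MN} showed that $\mu_{\Ga,A}$ is induced, on the $K$-theory of reduced crossed products, by a morphism in $KK^\Ga$ with weakly contractible cone. Suspensions of weakly contractible algebras are weakly contractible. So it is enough to prove that $K_0(A_0\rtr\Ga)=0$ for every weakly contractible $A_0$. Write a given class as $[p]-[I_k]$, with $p$ a projection over $A_0^+\rtr\Ga$.

Define linear subspaces $\mathcal E_\alpha$ of $M_4(\Ga)$, for ordinals $\alpha\leq\omega_1$, as follows. Put $\mathcal E_0=B_0(\Ga)$. Let $\mathcal E_{\alpha+1}$ be the set of weak$^*$ limits of sequences in $\mathcal E_\alpha$, and take unions at limit ordinals. The subspace $\mathcal E_{\omega_1}$ is weak$^*$ sequentially closed. Since the predual is separable, it is weak$^*$ closed, by the Krein--\v Smulian theorem. It therefore contains $1$.

By Example \ref{ex-one}, there is a least $\alpha$ such that some element of $\mathcal E_\alpha$ kills $p$. By construction $\alpha$ is not a limit ordinal, and by Proposition \ref{prop-limit} it is not a successor. So $\alpha=0$, and Theorem \ref{thm-unitary} gives $[p]=[I_k]$.

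The last assertion holds because $M_4$-AP implies exactness and $B_0(\Ga)$ contains the finitely supported functions.
\end{proof}

\subsection{Examples and quantitative statements}

\begin{corollary}\label{cor-class}
Let $\mathcal C$ be the smallest class of countable groups that contains
\begin{itemize}
\item the amenable groups,
\item the groups acting properly on finite dimensional CAT(0) cube complexes,
\item the lattices in simple Lie groups of real rank one with finite centre,
\end{itemize}
and that is closed under subgroups, extensions, measure equivalence and $W^*$-equivalence. Every group in $\mathcal C$ satisfies the Baum--Connes conjecture with coefficients.
\end{corollary}
\begin{proof}
Amenable groups have $M_4$-AP, because $1$ is a pointwise limit of normalized positive definite functions with finite support. The second family has it by \cite[Theorem 1.3]{V1}. The third has it by \cite[Theorem 1.8]{V2} and \cite[Theorem 0.8]{B2}. The property passes to subgroups \cite{V1} and to extensions \cite{V2}. It is invariant under von Neumann equivalence, which is implied by each of the two equivalences in the statement \cite{B1}.
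\end{proof}

Oyono-Oyono and Yu proved that the conjecture with coefficients implies their quantitative statements, uniformly in the coefficients. With the notation of \cite{OY}, we obtain the following.

\begin{corollary}
Let $\Ga$ be a finitely generated group with $M_4$-AP.
\begin{enumerate}
\item Given $d>0$, $0<\eps<1/4$ and $r\geq r_{\Ga,d,\eps}$, there is $d'\geq d$ such that, for all $A$, the kernel of $\mu^{\eps,r,d}_{\Ga,A,*}$ maps to zero in $KK^\Ga_*(C_0(P_{d'}(\Ga)),A)$.
\item There is $\lambda>1$ with the following property. Given $0<\eps<1/(4\lambda)$ and $r'>0$, there are $d$ and $r$ such that, for all $A$, the image of $K_*^{\eps,r'}(A\rtr\Ga)$ in $K_*^{\lambda\eps,r}(A\rtr\Ga)$ lies in the range of $\mu_{\Ga,A,*}^{\lambda\eps,r,d}$.
\end{enumerate}
\end{corollary}

\section{Further comments}\label{sec-comments}

The argument is specific to reduced crossed products, since the representations $\pi_\rr$ are built on $\ell^2(\Ga)$ from Hilbert spaces on which $\Ga$ need not act. This is unavoidable. The class $\mathcal C$ contains infinite Kazhdan groups, and for these the maximal assembly map is not onto.

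We have not proved the conjecture for all groups with AP. The number $4$ enters only through Lemma \ref{lem-chain}, which supplies three Hilbert seminorms. The largest is the one that enlarges the space carrying the Koszul complex. The middle one provides the finite rank maps of Lemma \ref{lem-quasicentral}. The smallest defines the realization to be reached. A Herz--Schur multiplier supplies only one such seminorm. If the conclusion of Theorem \ref{thm-change} held for every uniformly bounded set of realizations, the rest of the proof would give the conjecture for all groups with AP.

Vergara asks whether hyperbolic groups are $M_d$-weakly amenable for all $d$ \cite[Question 1.9]{V2}. A positive answer for $d=4$ would make Lafforgue's theorem \cite{L} a special case of Theorem \ref{thm-main}. On the other hand, $SL_3(\Z)$ does not have AP \cite{LS}, so no approximation property in this scale can settle the conjecture with coefficients for that group.

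\end{document}
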